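\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\U}{\mathcal U}
\newcommand{\Dt}{\partial_t}
\newcommand{\eb}{\varepsilon}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ree}{\operatorname{Re}}

\begin{document}

\title[Inertial manifolds for 2D Navier--Stokes]{Inertial manifolds for the 2D Navier--Stokes equations: existence on the sphere and a non-autonomous counterexample on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

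\begin{abstract}
We prove that the Navier--Stokes equations on the two-dimensional sphere, rotating or not, possess a Lipschitz inertial manifold for every positive viscosity and for external forces of any size. The force may be constant in time or merely translation bounded in $L^p(L^2)$, $p>2$; translation compactness is not needed. For every large $N$, the manifold is a graph over the spherical harmonics of degree at most $N$. We also show that the same statement is false on the square torus: there is a time-dependent force, bounded with all its derivatives, for which no inertial manifold exists.
\end{abstract}

\subjclass[2020]{35B42, 35B41, 35Q30}
\keywords{Navier--Stokes equations, inertial manifolds, non-autonomous equations, uniform attractors, averaging}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

The long-time behaviour of many dissipative PDEs, the 2D Navier--Stokes equations among them, is captured by a global attractor of finite fractal dimension, see \cite{CV,Tem}. One would like to conclude that the limit dynamics is that of a system of ODEs. A dimension bound, however, gives only a H\"older continuous parametrization of the attractor, and the resulting ODEs need not have unique solutions. The object which justifies the conclusion is an {\it inertial manifold} (IM), introduced by Foias, Sell and Temam \cite{FST}. It is a finite-dimensional invariant Lipschitz manifold such that every solution approaches exponentially some solution lying on it.
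\par
The same question arises when the external force $g$ depends on time. One then considers all forces $h$ from the hull $\mathcal H(g)$, that is, the weak closure of the time shifts $T(\tau)g:=g(\cdot+\tau)$. The uniform attractor has the form
\begin{equation}\label{1.attr}
\mathcal A=\bigcup_{h\in\mathcal H(g)}\mathcal K_h\big|_{t=0},
\end{equation}
where the kernel $\mathcal K_h$ consists of all complete bounded solutions with force $h$, see \cite{CV}. Lu, Wu and Zhong \cite{LWZ} and Zelik \cite{Z15} showed that $\mathcal A$ is compact and attracts in the strong topology for wide classes of forces which are not translation compact. This set may be infinite-dimensional, see \cite{CV,XKSZ} for estimates of its entropy. A reduction to ODEs should therefore be sought for each $h$ separately, by means of a time-dependent manifold.
\par
The classical construction of an IM needs a spectral gap. If the nonlinearity contains one derivative, two consecutive eigenvalues $\lambda<\lambda'$ of the linear part must satisfy
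\begin{equation}\label{1.gap}
\lambda'-\lambda>L\big(\sqrt\lambda+\sqrt{\lambda'}\big),
\end{equation}
where $L$ is the Lipschitz constant of the nonlinearity on an absorbing set, see \cite{Z14}. For the Navier--Stokes equations with a large force this fails even in the most favourable geometry, the sphere $\Sp^2$, where $(\lambda'-\lambda)/(\sqrt\lambda+\sqrt{\lambda'})\to1$. Inertial forms were proposed by Kwak \cite{Kw} on the torus and by Temam and Wang \cite{TW} on the sphere. Both works embed the equations into a larger system whose linear part has Jordan blocks, and the gap condition used there is not sufficient for such systems, see \cite{KZ22}. The spatial averaging method of Mallet-Paret and Sell \cite{MS} has given IMs for hyperviscous and otherwise regularized models, see \cite{GG,K18}. For the Navier--Stokes equations themselves the problem is discussed as open in \cite{KZ22,Z14}, and we are not aware of a solution for any surface or domain.
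\par
Our main result, Theorem \ref{Th5.main}, solves it on the sphere. {\it For every viscosity, every rotation speed and every $g\in L^p_b(\R,L^2)$, $p>2$, the Navier--Stokes equations on $\Sp^2$ possess an IM.} Its dimension and Lipschitz constant are uniform over the hull, and it does not depend on time if $g$ does not.
\par
The idea is as follows. Near the $N$-th eigenvalue, the gap and the transport operator $u\cdot\nabla$ are both of order $N$. The part of $u\cdot\nabla$ which preserves the eigenspaces is skew-symmetric, so it does not affect the cone condition, however large it is. The remaining part is removed by a change of variables which acts on finitely many eigenspaces near the gap and depends only on a few lowest modes of the solution. This change is not close to the identity. It works because the components of the transport operator commute to leading order. For linear eigenvalue problems, this is the averaging method of Weinstein \cite{W}, in the non-unitary form used by Sj\"ostrand \cite{Sj}. Solution-dependent changes of variables which remove a drift were used to construct IMs by Vukadinovic \cite{V} for the Smoluchowski equation and by Kostianko and Zelik \cite{KZ17} for 1D reaction-diffusion-advection systems.
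\par
Our second result, Theorem \ref{Th6.main}, shows that the geometry matters. {\it On the square torus there is a force, bounded with all derivatives in space and time, for which the Navier--Stokes equations have no IM.} Counterexamples were known for specially designed abstract parabolic equations \cite{EKZ} and reaction-diffusion-advection systems \cite{KZ17}. As in these works, and in those of Meshkov \cite{Me} and Rowan \cite{Ro} on linear equations, we pass a solution along an infinite chain of Fourier modes. The mechanism used here is a smooth shear flow which slows down the decay of one mode by more than the distance to the next.
\par
We do not settle the problem for time-independent forces on the torus, nor for domains with no-slip boundary conditions.
\par
Section \ref{s2} describes the equation and the class of forces. Section \ref{s3} contains the main technical tool, the averaging of the transport operator. In Section \ref{s4} we adapt the cone method to our setting. The IM on the sphere is constructed in Section \ref{s5}, and the counterexample in Section \ref{s6}.

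\section{Admissible external forces and dissipativity}\label{s2}

We consider the Navier--Stokes equations on the unit sphere $\Sp^2\subset\R^3$, with the Hodge Laplacian as the viscous term and with Coriolis parameter $f=\varkappa x_3$, $\varkappa\in\R$, see \cite{Il}. After rescaling time and velocity, we may assume that the viscosity equals one. The velocity is recovered from the scalar vorticity $\omega$ by $u=\U\omega:=\nabla^\perp\Delta^{-1}\omega$, and the equations read
\begin{equation}\label{2.ns}
\Dt\omega+A\omega+B(\omega)=\curl g(t),\qquad A:=-\Delta,\quad B(\omega):=\divv\big((\omega+f)\,\U\omega\big).
\end{equation}
Let $H^r$ be the Sobolev space of functions with zero mean, with norm $\|\omega\|_r:=\|A^{r/2}\omega\|_{L^2}$. Thus $H^{-1}$ is the space of flows with finite energy. We write $\|\cdot\|$ for the norm in $H^0$ and for the operator norm in $H^0$, and $\|\cdot\|_{0,-1}$ for the norm of operators from $H^0$ to $H^{-1}$.
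\par
The eigenvalues of $A$ are $\lambda_n=n(n+1)$, $n\ge1$. We denote by $\Pi_n$ the projector onto the spherical harmonics of degree $n$, with $\Pi_n=0$ for $n\le0$, and put
$$
P_N:=\sum_{n\le N}\Pi_n,\qquad Q_N:=1-P_N.
$$
The rank of $P_N$ is $N(N+2)$.
\par
Our only assumption on the force is that, for some $2<p<\infty$,
\begin{equation}\label{2.g}
\|g\|_{L^p_b}:=\sup_{t\in\R}\|g\|_{L^p(t,t+1;L^2(\Sp^2))}\le g_0.
\end{equation}
It is inherited by all $h\in\mathcal H(g)$. It covers all time-independent forces in $L^2$, and also forces which oscillate arbitrarily fast in both space and time.
\par
We fix $0<s<\min\{\frac12,1-\frac2p\}$. We will use the bound $\|\divv v\|_{-1}\le\|v\|_{L^2}$ and the inequalities
\begin{equation}\label{2.sob}
\|\U\omega\|_{L^\infty}\le C_0\|\omega\|_{s/2},\qquad \|\omega\,\U\zeta\|_{L^2}\le C\|\omega\|_s\|\zeta\|_{-s}.
\end{equation}
They follow from the embeddings $H^{1+s/2}\subset L^\infty$, $H^s\subset L^{2/(1-s)}$ and $H^{1-s}\subset L^{2/s}$.
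\par
The force will enter only through the linear response
$$
\bar\omega(t):=\int_{-\infty}^te^{-A(t-t')}\curl g(t')\,dt'.
$$
Indeed, the function $\eta:=\omega-\bar\omega$ solves
\begin{equation}\label{2.eta}
\Dt\eta+A\eta+B(\eta+\bar\omega(t))=0.
\end{equation}
Equation \eqref{2.ns} is globally well-posed in $H^{-1}$, see \cite{Il,Tem}. After the initial moment its solutions belong to $C(H^0)\cap L^2_{loc}(H^1)$.

\begin{proposition}\label{Prop2.dis}
There are $R,\gamma>0$, depending only on $p$, $s$, $\varkappa$ and $g_0$, such that
\begin{equation}\label{2.lin}
\|\bar\omega(t)\|_s\le R,\qquad \|\bar\omega(t)-\bar\omega(t')\|_s\le R|t-t'|^\gamma.
\end{equation}
Moreover, for every bounded $\mathcal B\subset H^{-1}$ there is $T_{\mathcal B}$ such that every solution with $\omega(\tau)\in\mathcal B$ satisfies
\begin{equation}\label{2.abs}
\|\eta(t)\|_s\le R,\qquad t\ge\tau+T_{\mathcal B}.
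\end{equation}
\end{proposition}
\begin{proof}
Let $s<s'<1-2/p$. The norm of $e^{-At}:H^{-1}\to H^{s'}$ is at most $Ct^{-(1+s')/2}e^{-t}$, and this function belongs to $L^{p/(p-1)}(0,1)$. Hence $\bar\omega$ is bounded in $H^{s'}$. Since $\Dt\bar\omega\in L^p_b(\R,H^{-2})$, it is H\"older continuous in $H^{-2}$. Interpolation gives \eqref{2.lin}.
\par
The operator $\omega\mapsto\U\omega\cdot\nabla f$ is a multiple of $\partial_\varphi A^{-1}$, where $\varphi$ is the longitude, so it is skew-symmetric. Therefore $(B(\omega),\omega)=(B(\omega),A^{-1}\omega)=0$, and
$$
\frac d{dt}\|\omega\|_{-1}^2+\|\omega\|^2\le\|g\|^2_{L^2},\qquad
\frac d{dt}\|\omega\|^2+\|\omega\|_1^2\le\|g\|^2_{L^2}.
$$
These inequalities give an absorbing ball in $H^0$. On this ball $B(\omega)$ is bounded in $H^{-3/2}$, because $L^{4/3}\subset H^{-1/2}$. As $s<1/2$, the Duhamel formula for \eqref{2.eta} on $[t-1,t]$ gives \eqref{2.abs}.
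\end{proof}

The following definition refers to the original equation, without any cut-off of the nonlinearity. We will use it on the torus as well.

\begin{definition}\label{Def2.IM}
Let $P$ be a spectral projector of $A$ of finite rank. A family $\mathcal M(t)\subset H^0$, $t\in\R$, is an {\it inertial manifold over $P$}, with Lipschitz constant $L$ and rate $\theta>0$, if the following conditions hold.
\par
1) $\mathcal M(t)=\{v+\Theta(t,v):\ v\in\mathcal D(t)\}$, where $\mathcal D(t)$ is open in $PH^0$ and $\Theta(t,\cdot):\mathcal D(t)\to(1-P)H^0$ is Lipschitz with constant $L$.
\par
2) A solution with $\omega(\tau)\in\mathcal M(\tau)$ satisfies $\omega(t)\in\mathcal M(t)$ for all $t\ge\tau$. A complete bounded solution satisfies $\omega(t)\in\mathcal M(t)$ for all $t\in\R$.
\par
3) For every bounded $\mathcal B\subset H^{-1}$ there are $T$ and $C$ with the following property. For every $\tau\in\R$ and every solution with $\omega(\tau)\in\mathcal B$, there is a solution $\omega^*(t)\in\mathcal M(t)$, $t\ge\tau+T$, such that
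$$
\|\omega(t)-\omega^*(t)\|\le Ce^{-\theta(t-\tau)},\qquad t\ge\tau+T.
$$
\end{definition}

\section{Averaging of the transport operator}\label{s3}

For $m\in\mathbb N$ and $a\in P_mH^0$, we put
$$
X(a)\zeta:=\U a\cdot\nabla\zeta=\divv(\zeta\,\U a),\qquad X_j(a):=\sum_n\Pi_{n+j}X(a)\Pi_n.
$$
We often omit the argument $a$. The operator $X$ is skew-symmetric, so $X_j^*=-X_{-j}$.
\par
Up to sign, $X\zeta=x\cdot(\nabla\psi\times\nabla\zeta)$, where $\psi=\Delta^{-1}a$ is a polynomial of degree at most $m$. Thus $X$ raises the degree of a polynomial by at most $m$. Together with skew-symmetry, this shows that $X_j=0$ for $|j|>m$.
\par
Let $\Lambda:=\sum_nn\Pi_n$. The group $e^{i\alpha\Lambda}$ is unitary in the complexification of every $H^r$, and
\begin{equation}\label{3.four}
e^{i\alpha\Lambda}Xe^{-i\alpha\Lambda}=\sum_{|j|\le m}e^{ij\alpha}X_j.
\end{equation}
Consequently,
\begin{equation}\label{3.X}
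\|X\|_{0,-1},\ \|X_j\|_{0,-1}\le\|\U a\|_{L^\infty},\qquad \|X_j\Pi_n\|\le(n+1)\|\U a\|_{L^\infty}.
\end{equation}
By \eqref{3.X}, the products $X_iX_j\Pi_n$ are $O(n^2)$. The commutators are one order smaller.

\begin{lemma}\label{Lem3.comm}
For $|i|,|j|\le m$ and $n>3m$, we have
$$
\|[X_i(a),X_j(a)]\Pi_n\|\le C_m\|a\|^2n.
$$
\end{lemma}
\begin{proof}
Let $\|a\|=1$. All constants below depend only on $m$. Put $Y_0:=X$ and $Y_{r+1}:=[A,Y_r]$. Then $Y_r$ is a scalar differential operator of order at most $r+1$, whose coefficients are bounded with all derivatives uniformly in $a$. Since $\lambda_{n'+j}-\lambda_{n'}=j(2n'+j+1)$, we have
$$
Y_r\Pi_{n'}=\sum_{|j|\le m}\big(j(2n'+j+1)\big)^rX_j\Pi_{n'}.
$$
Let $\ell_i(y)=\sum_{r=0}^{2m}c_{ir}y^r$ be the polynomial with $\ell_i(j)=\delta_{ij}$ for all integers $|j|\le m$. Define
$$
Z_i:=\sum_{r=0}^{2m}c_{ir}(2n)^{-r}Y_r.
$$
For $|n'-n|\le m$ we have $j(2n'+j+1)/(2n)=j+O(1/n)$. Hence, by \eqref{3.X},
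$$
Z_i\Pi_{n'}=\sum_{|j|\le m}\ell_i\Big(\frac{j(2n'+j+1)}{2n}\Big)X_j\Pi_{n'}=X_i\Pi_{n'}+O(1).
$$
Both $X_i$ and $Z_i$ change the degree by at most $m$, so
$$
[X_i,X_j]\Pi_n=[Z_i,Z_j]\Pi_n+O(n).
$$
Finally, $[Y_r,Y_{r'}]$ is a differential operator of order at most $r+r'+1$. Thus $\|[Y_r,Y_{r'}]\Pi_n\|\le Cn^{r+r'+1}$, and $[Z_i,Z_j]\Pi_n=O(n)$.
\end{proof}

We now fix the position $N$ of the gap and write $\Sigma_K:=\sum_{|n-N|\le K}\Pi_n$. For $K\ge2m$ and $N\ge4(K+1)$, define
\begin{equation}\label{3.Phi}
\Phi(a):=\frac1{2N}\sum_{0<|j|\le m}\frac1j\,\Sigma_KX_j(a)\Sigma_K,\qquad G(a):=e^{\Phi(a)}.
\end{equation}
The operator $\Phi(a)$ is self-adjoint and linear in $a$. The operator $G(a)$ preserves $\Sigma_KH^0$ and equals the identity on its orthogonal complement, which contains $P_mH^0$.

\begin{proposition}\label{Prop3.av}
Let $\mu>0$ and $m\in\mathbb N$, and let $a\in P_mH^0$ satisfy $\|\U a\|_{L^\infty}\le\mu$. For every $K\ge2m$ and all $N\ge N_0(\mu,m,K)$, the following hold.
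\par
1) $\|\Phi(a)\|\le\|\U a\|_{L^\infty}$. The norms of $G(a)^{\pm1}$ in $H^r$, $|r|\le1$, do not exceed $2\exp\|\U a\|_{L^\infty}$. Their first and second derivatives in $a$ are bounded in these norms by $C_{\mu,m}$.
\par
2) We have
\begin{equation}\label{3.conj}
G(a)\big(A+X(a)\big)G(a)^{-1}=A+X_0(a)+E(a),
\end{equation}
where $E(a)$ and its derivative in $a$ are bounded in the norm $\|\cdot\|_{0,-1}$ by $C_{\mu,m}$.
\par
Here $C_{\mu,m}$ is independent of $K$ and $N$. Moreover:
\par
3) For every $J\in\mathbb N$ and $\eb>0$ there is $K\ge J+2m$ such that $\|E(a)\Sigma_J\|_{0,-1}\le\eb$ for all large $N$, uniformly in $a$.
\end{proposition}
\begin{proof}
By \eqref{3.four},
$$
\sum_{j\ne0}\frac{X_j}j=\frac i{2\pi}\int_0^{2\pi}(\alpha-\pi)\,e^{i\alpha\Lambda}Xe^{-i\alpha\Lambda}\,d\alpha.
$$
Therefore
$$
\|\Phi\|\le\frac\pi{4N}\|X\Sigma_K\|\le\frac{\pi(N+K+1)}{4N}\|\U a\|_{L^\infty}\le\|\U a\|_{L^\infty}.
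$$
It will be important that this bound does not involve $m$. For $|n-N|\le K$ the numbers $\sqrt{\lambda_n}$ differ by a factor of at most $2$. The remaining claims of 1) now follow from the exponential series and the inequality $\|\U a\|_{L^\infty}\le C_m\|a\|$.
\par
To prove 2), differentiate $e^{\rho\Phi}(A+\rho X+(1-\rho)X_0)e^{-\rho\Phi}$ in $\rho\in[0,1]$. This gives \eqref{3.conj} with
\begin{equation}\label{3.E}
\begin{gathered}
E=\int_0^1e^{\rho\Phi}D_\rho e^{-\rho\Phi}\,d\rho,\\
D_\rho:=X-X_0-[A,\Phi]+[\Phi,\rho X+(1-\rho)X_0].
\end{gathered}
\end{equation}
Furthermore,
\begin{equation}\label{3.hom}
[A,\Phi]=\sum_{j\ne0}\ \sum_{|n-N|\le K}\frac{2n+j+1}{2N}\,\Sigma_KX_j\Pi_n=\Sigma_K(X-X_0)\Sigma_K+D',
\end{equation}
where $\|D'\|\le C_{m,K}\|a\|$ by \eqref{3.X}. The range of $D'$ lies in $\Sigma_KH^0$, so
$$
\|D'\|_{0,-1}\le C_{m,K}N^{-1}\|a\|\le\|a\|
$$
for large $N$. Thus $D_\rho$ is the sum of a linear and a quadratic function of $a$, with coefficients bounded in $\|\cdot\|_{0,-1}$ by $C_m$. This proves 2).
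\par
Let $\Sigma':=\Sigma_{K-2m}$. In $D_\rho\Sigma'$, all the projectors $\Sigma_K$ coming from \eqref{3.Phi} and \eqref{3.hom} may be dropped. Hence $(X-X_0-[A,\Phi])\Sigma'=-D'\Sigma'$ and, by Lemma \ref{Lem3.comm},
$$
\|[\Phi,X_j]\Sigma'\|\le\frac1{2N}\sum_{i\ne0}\|[X_i,X_j]\Sigma'\|\le C_{\mu,m,K}.
$$
All these operators take values in $\Sigma_KH^0$, so $\|D_\rho\Sigma'\|_{0,-1}\le C_{\mu,m,K}/N$.
\par
On the other hand, $\Phi$ changes the degree by at most $m$. So $(1-\Sigma')\Phi^r\Sigma_J=0$ whenever $rm\le K-2m-J$. We expand $e^{-\rho\Phi}$ in \eqref{3.E} and obtain
$$
\|E\Sigma_J\|_{0,-1}\le\frac{C_{\mu,m,K}}N+C_{\mu,m}\sum_{r>(K-2m-J)/m}\frac{\mu^r}{r!}.
$$
Choosing first $K$ and then $N$ large, we get 3).
\end{proof}

\section{Invariant cones and invariant manifolds: a brief reminder}\label{s4}

The method of this section is classical, see \cite{MS,Z14}. We give the proofs because our nonlinearity has a large skew-symmetric part. Consider the equation
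\begin{equation}\label{4.eq}
\Dt z+Az+F(t,z)=0,
\end{equation}
where $F:\R\times H^0\to H^{-1}$ is continuous, bounded, and globally Lipschitz in $z$ uniformly in $t$. It is globally well-posed in $H^0$. For a solution $z$, a difference $\zeta$ of two solutions and $t\ge t_0$, the Duhamel formula gives
\begin{gather}
\|Q_Nz(t)\|\le\|Q_Nz(t_0)\|+C_*,\label{4.Q}\\
\|\zeta(t)\|\le Ce^{C(t-t_0)}\|\zeta(t_0)\|,\qquad \|\zeta(t_0+1)\|_s\le C\|\zeta(t_0)\|.\label{4.lip}
\end{gather}
In this section the constants may depend on $N$. For $1\le J<N$ we introduce an equivalent Hilbert norm in $H^0$, which gives more weight to the modes far from the gap:
\begin{equation}\label{4.norm}
|\zeta|^2:=\|\Sigma_J\zeta\|^2+J\|(1-\Sigma_J)\zeta\|^2.
\end{equation}

\begin{proposition}\label{Prop4.cone}
Let $0<\sigma\le1$ and $\theta:=(N+1)^2$. Assume that, for all $t$, $z_1$, $z_2$ and $\zeta:=z_1-z_2$, we can write $F(t,z_1)-F(t,z_2)=\mathcal S+\mathcal R$, where
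\begin{equation}\label{4.ass}
(\mathcal S,P_N\zeta)=(\mathcal S,Q_N\zeta)=0,\qquad \|\mathcal R\|_{-1}\le\frac{\sigma^2}4|\zeta|.
\end{equation}
Let $\mathcal N(t)$ be the set of values at time $t$ of all complete solutions of \eqref{4.eq} for which $Q_Nz$ is bounded. Then $\mathcal N(t)$ is the graph of a map $P_NH^0\to Q_NH^0$ which is bounded by $C_*$ and Lipschitz with constant $\sigma$. For every solution $z$ on $[t_0,\infty)$ there is a solution $z^*(t)\in\mathcal N(t)$ such that
\begin{equation}\label{4.track}
\|z(t)-z^*(t)\|\le Ce^{-\theta(t-t_0)}(1+\|z(t_0)\|),\qquad t\ge t_0.
\end{equation}
\end{proposition}
\begin{proof}
One checks directly that
$$
|\lambda_n-\theta|\ge\max\{n,N+1\}\max\{1,|n-N|\}.
$$
In particular, $\lambda_n\le(N+2)|\lambda_n-\theta|$. So the form $\mathcal E(\zeta):=\sum_n|\lambda_n-\theta|\,\|\Pi_n\zeta\|^2$ satisfies
$$
(N+1)|\zeta|^2\le\mathcal E(\zeta),\qquad \|\zeta\|_1^2\le(N+2)\mathcal E(\zeta),\qquad |\zeta|\,\|\zeta\|_1\le2\mathcal E(\zeta).
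$$
Let $\zeta$ be a difference of two solutions, and let $V:=\|Q_N\zeta\|^2-\sigma^2\|P_N\zeta\|^2$. Multiply the equation for $\zeta$ by $Q_N\zeta-\sigma^2P_N\zeta$. Since $\lambda_N<\theta<\lambda_{N+1}$, assumption \eqref{4.ass} gives
$$
\frac12\frac{dV}{dt}+\theta V\le-\sigma^2\mathcal E(\zeta)+\frac{\sigma^2}4|\zeta|\,\|\zeta\|_1\le-\frac{\sigma^2}2\|\zeta\|^2.
$$
Suppose that $V(t_1)\ge0$. Then for $t_0\le t_1$ we have $V(t_0)\ge0$ and
$$
\sigma^2\int_{t_0}^{t_1}e^{2\theta(t-t_0)}\|\zeta(t)\|^2\,dt\le V(t_0)\le\|Q_N\zeta(t_0)\|^2.
$$
Together with \eqref{4.lip}, this shows that
\begin{equation}\label{4.sq}
V(t_1)\ge0\ \Longrightarrow\ \|\zeta(t)\|\le Ce^{-\theta(t-t_0)}\|Q_N\zeta(t_0)\|,\quad t_0\le t\le t_1.
\end{equation}
Fix $t_1$ and $v\in P_NH^0$. For $t_0<t_1$, consider the solutions with $z(t_0)\in P_NH^0$. The map $z(t_0)\mapsto P_Nz(t_1)$ is a bounded continuous perturbation of a linear isomorphism, so it is onto by the Brouwer theorem. Thus there is a solution $z^{t_0}$ with $P_Nz^{t_0}(t_1)=v$ and $\|Q_Nz^{t_0}\|\le C_*$. By \eqref{4.sq}, these solutions converge locally uniformly as $t_0\to-\infty$. Hence $\mathcal N(t_1)$ contains a point over $v$ whose $Q_N$-component is bounded by $C_*$.
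\par
If two points of $\mathcal N(t_1)$ satisfy $V\ge0$, then \eqref{4.sq} with $t_0\to-\infty$ shows that they coincide. So $\mathcal N(t_1)$ is a graph with Lipschitz constant $\sigma$.
\par
Finally, given $z$ and $t_1>t_0$, take the solution $z_{t_1}^*(t)\in\mathcal N(t)$ such that $P_Nz^*_{t_1}(t_1)=P_Nz(t_1)$. By \eqref{4.sq}, it satisfies \eqref{4.track} on $[t_0,t_1]$. In particular, the points $z^*_{t_1}(t_0)$ lie in a bounded, hence precompact, subset of $\mathcal N(t_0)$. Any limit point as $t_1\to\infty$ gives the required $z^*$.
\end{proof}

\section{Application: inertial manifolds on the sphere}\label{s5}

\begin{theorem}\label{Th5.main}
Let $p>2$, $\varkappa\in\R$ and $g_0>0$. There exist $L$ and $N_0$ such that, for every $N\ge N_0$ and every force $g$ satisfying \eqref{2.g}, the Navier--Stokes equations \eqref{2.ns} on $\Sp^2$ possess an inertial manifold $\mathcal M_g(t)$ over $P_N$, with Lipschitz constant $L$ and rate $(N+1)^2$. The constants in Definition \ref{Def2.IM} are uniform in $g$, and
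\begin{equation}\label{5.shift}
\mathcal M_{T(\tau)g}(t)=\mathcal M_g(t+\tau).
\end{equation}
In particular, the manifold is constant or periodic in time whenever $g$ is.
\end{theorem}

The proof occupies the next three subsections. With $R$ from Proposition \ref{Prop2.dis} and $C_0$ from \eqref{2.sob}, we set
$$
R_1:=2Re^{2C_0R}+1,\quad \mu:=C_0(R_1+R),\quad M:=e^\mu,\quad \sigma:=\frac1{4M^2},\quad \eb:=\frac{\sigma^2}{12},
$$
and $\mathcal C:=\{z:\|z\|_s\le R_1\}$. The integers $m$, $J$, $K$, $N$ will be chosen in this order. Until they are fixed, $C$ denotes constants independent of all four, and $C_m$ denotes constants which may depend on $m$ but not on $J$, $K$, $N$.

\subsection{The change of variables}
The function $\Dt\bar\omega$ need not be bounded, so we smooth the low modes of $\bar\omega$ in time:
$$
b(t):=m\int_{t-1/m}^tP_m\bar\omega(t')\,dt'.
$$
By \eqref{2.lin}, $b$ is continuously differentiable and
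\begin{equation}\label{5.b}
\|b\|_s\le R,\qquad \|\Dt b\|\le2mR,\qquad \|b-P_m\bar\omega\|_s\le Rm^{-\gamma}.
\end{equation}
The new variable is
\begin{equation}\label{5.change}
z:=G(a)\eta,\qquad a:=P_m\eta+b(t).
\end{equation}
Since $P_mz=P_m\eta$, this change is globally invertible:
$$
a=a(t,z)=P_mz+b(t),\qquad \eta=G(a)^{-1}z.
$$
By Proposition \ref{Prop3.av},
\begin{equation}\label{5.ball}
\|\eta\|_s\le R\ \Longrightarrow\ \|z\|_s\le R_1-1.
\end{equation}
Conversely, if $z\in\mathcal C$, then $\|\U a\|_{L^\infty}\le\mu$, and $\eta$ and $\omega=\eta+\bar\omega$ are bounded in $H^s$ by $C$.
\par
Along solutions of \eqref{2.eta}, the time derivative of $a$ equals
$$
\dot a(t,z):=\Dt b-P_m\big(A\eta+B(\omega)\big),
$$
which we regard as a function of $t$ and $z$. By \eqref{3.conj}, equation \eqref{2.eta} is equivalent to
\begin{equation}\label{5.z}
\Dt z+Az+X_0(a)\Sigma_Jz+F_1(t,z)=0,
\end{equation}
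where
\begin{equation}\label{5.F1}
F_1:=\big[X_0(a)(1-\Sigma_J)+E(a)\big]z+G(a)\big[B(\omega)-X(a)\eta\big]-DG(a)[\dot a]\,\eta.
\end{equation}

\begin{lemma}\label{Lem5.lip}
One can choose $m$, then any sufficiently large $J$, and then $K$, so that for all sufficiently large $N$
$$
\|F_1(t,z_1)-F_1(t,z_2)\|_{-1}\le\eb|z_1-z_2|,\qquad z_1,z_2\in\mathcal C,\ \ t\in\R.
$$
\end{lemma}
\begin{proof}
The map $F_1(t,\cdot):H^s\to H^{-1}$ is smooth and $\mathcal C$ is convex. It is therefore enough to estimate the derivative at $z\in\mathcal C$ in a direction $\zeta$. We denote this derivative by a prime and put $\zeta^o:=(1-\Sigma_J)\zeta$. Then
\begin{equation}\label{5.low}
\|a'\|=\|P_m\zeta\|\le\|\zeta^o\|,\qquad \|\zeta\|_{-s}\le\|\zeta^o\|+CN^{-s}\|\zeta\|.
\end{equation}
By Proposition \ref{Prop3.av},
\begin{equation}\label{5.etap}
\|\eta'\|_r\le2M\|\zeta\|_r+C_m\|\zeta^o\|,\qquad r\in\{0,-s\}.
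\end{equation}
We treat the three terms of \eqref{5.F1} in turn.
\par
By \eqref{3.X} and Proposition \ref{Prop3.av}, the derivative of the first term is bounded in $H^{-1}$ by
$$
C_m\|\zeta^o\|+\|E(a)\Sigma_J\|_{0,-1}\|\zeta\|.
$$
In the second term the bracket is bounded in $H^{-1}$ by $C$, so differentiating $G(a)$ contributes at most $C_m\|\zeta^o\|$. The derivative of the bracket is
$$
\divv\big(\eta'\,\U(\omega-a)+(\omega+f)\,\U\eta'-\eta\,\U a'\big).
$$
Here $\omega-a=Q_m\omega+(P_m\bar\omega-b)$. By \eqref{2.sob} and \eqref{5.b},
$$
\|\U(\omega-a)\|_{L^\infty}\le C\delta_m,\qquad \delta_m:=m^{-s/2}+m^{-\gamma}.
$$
Hence, using \eqref{2.sob} again, the derivative of the bracket is bounded in $H^{-1}$ by
$$
C\delta_m\|\eta'\|+C\|\eta'\|_{-s}+C_m\|a'\|.
$$
By \eqref{5.low} and \eqref{5.etap}, the second term contributes in total at most
$$
C_m\|\zeta^o\|+C(\delta_m+N^{-s})\|\zeta\|.
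$$
In the third term we have $\|\dot a\|\le C_m$ and $\|\dot a'\|\le C_m\|\zeta\|$. So its derivative is bounded in $H^0$ by $C_m\|\zeta\|$. This term takes values in $\Sigma_KH^0$, and therefore the bound in $H^{-1}$ is $C_mN^{-1}\|\zeta\|$.
\par
Since $\|\zeta\|\le|\zeta|$ and $\|\zeta^o\|\le J^{-1/2}|\zeta|$, we arrive at
$$
\|F_1'\|_{-1}\le\big(C\delta_m+C_mJ^{-1/2}+\|E(a)\Sigma_J\|_{0,-1}+C_mN^{-s}\big)|\zeta|.
$$
The four summands are made smaller than $\eb/4$ by choosing $m$, $J$, $K$ and $N$ in turn. For the third one we use part 3) of Proposition \ref{Prop3.av}.
\end{proof}

\subsection{The prepared equation}
The set $\mathcal C$ is closed and convex in $H^0$. Let $\pi:H^0\to\mathcal C$ be the nearest point projection in the Hilbert norm \eqref{4.norm}, so that $|\pi z_1-\pi z_2|\le|z_1-z_2|$. We use $\pi$ to cut off $F_1$. The skew-symmetric term needs a slowly varying cut-off instead:
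$$
\vartheta(r):=\min\Big\{1,\ \frac\eb\mu\max\big\{0,\log\frac1r\big\}\Big\},\qquad \vartheta(0):=1.
$$
We define
\begin{equation}\label{5.prep}
F(t,z):=\vartheta(\|\Sigma_Jz\|)\,X_0\big(a(t,\pi z)\big)\Sigma_Jz+F_1(t,\pi z).
\end{equation}

\begin{lemma}\label{Lem5.prep}
If $J$ and then $N$ are large enough, the function \eqref{5.prep} satisfies all assumptions of Proposition \ref{Prop4.cone}, and equations \eqref{4.eq} and \eqref{5.z} coincide for $z\in\mathcal C$.
\end{lemma}
\begin{proof}
On $\mathcal C$ we have $\|\Sigma_Jz\|\le CN^{-s}$, so $\vartheta=1$ there for large $N$. This gives the last claim. Since $\vartheta(r)=0$ for $r\ge1$, the function $F$ is bounded. It is continuous in $t$ by \eqref{2.lin}.
\par
Let $\zeta=z_1-z_2$, $y_i:=\Sigma_Jz_i$, $\vartheta_i:=\vartheta(\|y_i\|)$ and $a_i:=a(t,\pi z_i)$. By symmetry, we may assume that $\|y_2\|\le\|y_1\|$. Put
$$
\mathcal S:=\vartheta_1X_0(a_1)\Sigma_J\zeta.
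$$
The operator $X_0(a_1)$ is skew-symmetric and commutes with every $\Pi_n$. Hence $\mathcal S$ is orthogonal to $P_N\zeta$ and to $Q_N\zeta$. Moreover, $\|\mathcal S\|_{-1}\le\mu\|\zeta\|$. The remainder is
$$
\mathcal R=(\vartheta_1-\vartheta_2)X_0(a_1)y_2+\vartheta_2X_0(a_1-a_2)y_2+F_1(t,\pi z_1)-F_1(t,\pi z_2).
$$
By \eqref{3.X}, its first term is bounded in $H^{-1}$ by
$$
\mu|\vartheta_1-\vartheta_2|\,\|y_2\|\le\eb\|y_2\|\log\frac{\|y_1\|}{\|y_2\|}\le\eb\|y_1-y_2\|\le\eb|\zeta|.
$$
Since $\vartheta_2\|y_2\|\le1$, the second term is bounded by
$$
C_m\|P_m(\pi z_1-\pi z_2)\|\le C_mJ^{-1/2}|\zeta|\le\eb|\zeta|
$$
if $J$ is large. Together with Lemma \ref{Lem5.lip}, this gives $\|\mathcal R\|_{-1}\le3\eb|\zeta|=\frac{\sigma^2}4|\zeta|$. In particular, $F$ is globally Lipschitz.
\end{proof}

\subsection{Return to the Navier--Stokes equations}
\begin{proof}[Proof of Theorem \ref{Th5.main}]
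Let $\mathcal N(t)$ be the manifold given by Proposition \ref{Prop4.cone} for the nonlinearity \eqref{5.prep}. Let $\mathcal N^0(t)$ consist of those points of $\mathcal N(t)$ whose trajectories satisfy $\sup_{t'\ge t}\|z(t')\|_s<R_1$. We define
$$
\mathcal M_g(t):=\big\{\bar\omega(t)+G(a(t,z))^{-1}z:\ z\in\mathcal N^0(t)\big\}.
$$
Every step of the construction commutes with time shifts, and all constants depend on $g$ only through $g_0$. This gives \eqref{5.shift} and the uniformity in $g$. It remains to check Definition \ref{Def2.IM}.
\par
{\it Invariance.} Trajectories starting on $\mathcal N^0(t)$ stay on $\mathcal N^0(t')\subset\mathcal C$ for $t'\ge t$. By Lemma \ref{Lem5.prep}, they correspond to solutions of \eqref{2.ns}. A complete bounded solution of \eqref{2.ns} satisfies $\|z(t)\|_s\le R_1-1$ for all $t$, by \eqref{2.abs} and \eqref{5.ball}. It is therefore a complete bounded solution of \eqref{4.eq}, and $z(t)\in\mathcal N^0(t)$.
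\par
{\it Tracking.} Let $\omega(\tau)\in\mathcal B$ and $t_0:=\tau+T_{\mathcal B}$. For $t\ge t_0$, the corresponding $z$ solves \eqref{4.eq} and $\|z(t)\|_s\le R_1-1$. Let $z^*$ satisfy \eqref{4.track}. By \eqref{4.lip}, the same estimate holds in $H^s$ for $t\ge t_0+1$. So, after a further fixed time, $\|z^*(t)\|_s\le R_1-\frac12$ and $z^*(t)\in\mathcal N^0(t)$. The map $z\mapsto\omega$ is Lipschitz on $\mathcal C$ in the norm of $H^0$, and condition 3) follows.
\par
{\it Openness.} We show that $\mathcal N^0(t)$ is open in $\mathcal N(t)$. The vorticities corresponding to points of $\mathcal C$ form a bounded set. Let $T_1$ be its absorption time from Proposition \ref{Prop2.dis}.
\par
On $\mathcal N$, equation \eqref{4.eq} reduces to an ODE with a Lipschitz right-hand side. Thus $z(t-1)$ depends continuously on $z(t)\in\mathcal N(t)$. By \eqref{4.lip}, so does the trajectory on $[t,t+T_1]$, uniformly in the norm of $H^s$. Hence a trajectory starting on $\mathcal N(t)$ close to a point of $\mathcal N^0(t)$ satisfies $\sup_{[t,t+T_1]}\|z\|_s<R_1$. On this interval it corresponds to a solution of \eqref{2.ns}. The continuation of that solution satisfies $\|z\|_s\le R_1-1$ after time $t+T_1$, so it still solves \eqref{4.eq}. Thus the starting point belongs to $\mathcal N^0(t)$.
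\par
{\it The graph property.} Let $z_1,z_2\in\mathcal N^0(t)$ and $\zeta=z_1-z_2$. Then
$$
\omega_1-\omega_2=G(a_1)^{-1}\zeta+\big(G(a_1)^{-1}-G(a_2)^{-1}\big)\Sigma_Kz_2,
$$
and the last term is bounded by $C_mN^{-s}\|P_N\zeta\|$. The operator $G(a_1)^{-1}$ is self-adjoint, with spectrum in $[M^{-1},M]$. Since $\|Q_N\zeta\|\le\sigma\|P_N\zeta\|$, for large $N$ we have
$$
(\omega_1-\omega_2,P_N\zeta)\ge\big(M^{-1}-M\sigma-C_mN^{-s}\big)\|P_N\zeta\|^2\ge\frac1{2M}\|P_N\zeta\|^2.
$$
Consequently,
$$
\|\omega_1-\omega_2\|\le2M\|P_N\zeta\|\le4M^2\|P_N(\omega_1-\omega_2)\|.
$$
So $\mathcal M_g(t)$ is a graph over $\mathcal D(t):=P_N\mathcal M_g(t)$ with Lipschitz constant $L=4M^2$. The map $P_Nz\mapsto P_N\omega$ is continuous and injective on the open set $P_N\mathcal N^0(t)$. By invariance of domain, its image $\mathcal D(t)$ is open.
\end{proof}

Applying the theorem to all forces in the hull, we obtain the reduction of the attractor \eqref{1.attr}.

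\begin{corollary}\label{Cor5.form}
Let $g$ satisfy \eqref{2.g} and let $N\ge N_0$. Then $\mathcal A\subset\bigcup_{h\in\mathcal H(g)}\mathcal M_h(0)$. Every $\omega\in\mathcal K_h$ has the form $\omega=v+\Theta_h(t,v)$, where $v=P_N\omega$ solves the system of $N(N+2)$ ODEs
$$
\frac{dv}{dt}+Av+P_NB\big(v+\Theta_h(t,v)\big)=P_N\curl h(t),
$$
whose nonlinearity is Lipschitz in $v$, uniformly in $t$ and $h$. If $g$ does not depend on time, then $P_N$ is a bi-Lipschitz embedding of the global attractor into $\R^{N(N+2)}$.
\end{corollary}

\begin{remark}
If $\curl g$ is odd in $x_3$, the whole construction can be carried out in the invariant subspace of odd functions. This gives an IM for the Navier--Stokes equations on a hemisphere with the free boundary conditions $u\cdot n=0$, $\omega=0$.
\end{remark}

\section{A counterexample on the torus}\label{s6}

We now consider \eqref{2.ns} with $f=0$ on $\T^2=(\R/2\pi\mathbb Z)^2$, for velocities and forces with zero mean. Points are denoted by $(x,y)$, and $e_k:=e^{i(k_1x+k_2y)}$. Notation introduced in Sections \ref{s3}--\ref{s5} is not carried over.

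\begin{theorem}\label{Th6.main}
There are a force $g$, bounded on $\R\times\T^2$ with all its derivatives, and a number $n_0$ with the following property. For every integer $n\ge n_0$ and every $\delta>0$ there exist $h\in\mathcal H(g)$, solutions $\omega_\pm\in\mathcal K_h$ and $c>0$ such that
\begin{equation}\label{6.main}
\big\|c\big(\omega_+(t)-\omega_-(t)\big)-e^{-n^2t}\cos ny\big\|\le\delta,\qquad t\ge0.
\end{equation}
The Navier--Stokes equations with the force $g$ have no inertial manifold, over any spectral projector of finite rank.
\end{theorem}

Two functions $\Omega\pm\zeta$ solve \eqref{2.ns} with the same force exactly when
\begin{equation}\label{6.lin}
\Dt\zeta+A\zeta+U\cdot\nabla\zeta+\U\zeta\cdot\nabla\Omega=0,\qquad U:=\U\Omega.
\end{equation}
The force is then determined by $\Omega$ and $\zeta$. We may therefore treat $U$ as a control in the linear equation \eqref{6.lin}. The control is real, but we allow complex $\zeta$ until the last step.
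\par
We use two kinds of controls. If $A\Omega=\lambda\Omega$, then \eqref{6.lin} becomes
\begin{equation}\label{6.eig}
\Dt\zeta+A\zeta+U\cdot\nabla(1-\lambda A^{-1})\zeta=0.
\end{equation}
If $U=(V(t,y),0)$ is a shear flow, then the form $\zeta=e^{iqx}\phi(t,y)$ is preserved, and
\begin{equation}\label{6.shear}
\Dt\phi=(\partial_y^2-q^2)\phi-iqV\phi+iqV_{yy}(\partial_y^2-q^2)^{-1}\phi.
\end{equation}
In particular, shear flows do not affect the modes $e_{(0,n)}$.

\subsection{Slowing down a Fourier mode}
Let $d$ be a large integer, to be fixed in the next lemma. For large $n$, let $q:=n-d$, let $l$ be the least positive integer with $q^2+l^2>(n+1)^2$, and let $k:=(q,l)$. Then
\begin{equation}\label{6.k}
2dn\le l^2\le3dn,\qquad (n+1)^2<|k|^2\le n^2+3n.
\end{equation}
Without control, $e_k$ decays faster than $e_{(0,n+1)}$. We show that a bounded shear flow can make it decay more slowly than $e_{(0,n)}$ for as long as we wish.

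\begin{lemma}\label{Lem6.slow}
There are $d$ and constants $M_j$, $j\ge0$, such that the following holds for all large $n$ and all $T\ge2$. There is a real function $V(t,y)$ with zero mean in $y$, vanishing for $t\le0$, such that $\|V\|_{C^j(\R\times\T)}\le M_j$ for all $j$. The solution of \eqref{6.shear} with $\phi(0)=e^{ily}$ has the form $\phi=e^{ily+\xi_0(t)+\xi(t,y)}$, where, for $t\ge T$,
\begin{gather}
\|V(t)\|_{C^2}+\|\xi(t)\|_{L^\infty}\le C_ne^{T-t},\label{6.dec}\\
\Ree\xi_0(t)\ge-(n^2-n)T-C_n(1+t-T).\label{6.gain}
\end{gather}
The constant $C_n$ is independent of $T$.
\end{lemma}
\begin{proof}
We require $\xi$ to have zero mean in $y$, and write $\xi_y=lW$ and $qV=l^2v$. Put
$$
\kappa(W):=(\partial_y+il+lW-q)^{-1}(\partial_y+il+lW+q)^{-1}1,
$$
so that $(\partial_y^2-q^2)^{-1}\phi=\kappa\phi$. Denoting the mean in $y$ by $\langle\cdot\rangle$, we find that \eqref{6.shear} is equivalent to
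\begin{gather}
\Dt W=W_{yy}+l\partial_y\big(2iW-iv+W^2+i\kappa v_{yy}\big),\label{6.W}\\
\Dt\xi_0=-|k|^2+l^2\langle W^2+i\kappa v_{yy}\rangle.\label{6.xi}
\end{gather}
By \eqref{6.xi}, a nearly real $W$ slows down the decay. We keep $W$ nearly real by feedback.
\par
Let $\rho(t)$ vanish outside $(0,T)$, equal $1$ on $[1,T-1]$, and satisfy $|\rho^{(j)}|\le C^{j+1}(j!)^{3/2}$. In this proof $C$ denotes absolute constants. For a small $\eb>0$ we set
$$
W_0:=\eb\rho(t)\cos y,\qquad W=W_0+Z,\qquad v=2W_0+\mathcal FZ,
$$
where $Z=\sum_{m\ne0}Z_m(t)e^{imy}$ is unknown and
$$
\mathcal FZ:=8\Ree\sum_{m=1}^{4l}Z_{-m}e^{-imy}.
$$
Then $v$ is real and has zero mean, and \eqref{6.W} becomes
\begin{equation}\label{6.Z}
\Dt Z=\mathcal LZ+l\partial_y\big(W^2+i\kappa v_{yy}\big)+(\partial_y^2-\Dt)W_0,
\end{equation}
with the real-linear operator $\mathcal LZ:=Z_{yy}+l\partial_y(2iZ-i\mathcal FZ)$.
\par
For $1\le m\le4l$ we have
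$$
(\mathcal LZ)_{-m}=-(m^2+2lm)Z_{-m},\qquad (\mathcal LZ)_m=-(m^2+2lm)Z_m+4lm\overline{Z_{-m}}.
$$
For $|m|>4l$ we have $(\mathcal LZ)_m=-(m^2+2lm)Z_m$ and $m^2+2lm\ge2l|m|$. Thus, on each pair of modes $\pm m$, the norm of $e^{t\mathcal L}$ is at most $Ce^{-l|m|t}$.
\par
Let $\mathfrak A$ be the space of smooth functions on $\R\times\T$ which vanish for $t\le0$ and have finite norm
$$
\|Z\|_{\mathfrak A}:=\sum_{m\in\mathbb Z}\sum_{j\ge0}\frac{e^{|m|}}{(j!)^2}\sup_{t\in\R}\varpi(t)|\Dt^jZ_m(t)|,\qquad \varpi(t):=\max\{1,e^{t-T}\}.
$$
It is a Banach algebra by the Leibniz rule. Since $\varpi(t)\le e^{|t-t'|}\varpi(t')$ and $l\ge2$, the operator
$$
\mathcal TY(t):=\int_{-\infty}^te^{(t-t')\mathcal L}\,l\partial_yY(t')\,dt'
$$
is bounded in $\mathfrak A$ by an absolute constant.
\par
Adjoin the constants to $\mathfrak A$. In the resulting algebra, the operators $(\partial_y+il\pm q)^{-1}$ have norm at most $1/q$. For $\|W\|_{\mathfrak A}\le1$ and $l\le q/2$, the Neumann series shows that $\kappa(W)$ is bounded by $4q^{-2}$ and is Lipschitz in $W$ with constant $Clq^{-3}$. Also $\|v_{yy}\|_{\mathfrak A}\le16l^2\|v\|_{\mathfrak A}$, because $v$ contains only modes with $|m|\le4l$.
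\par
Equation \eqref{6.Z} is solved by a fixed point of the map
$$
Z\mapsto\mathcal T\big(W^2+i\kappa v_{yy}-l^{-1}\eb(\rho+\rho')\sin y\big).
$$
On the ball $\|Z\|_{\mathfrak A}\le\eb^{3/2}$, this map is bounded by $C(\eb^2+l^2q^{-2}+l^{-1})$ and has Lipschitz constant at most $C(\eb+l^2q^{-2})$. We fix a small absolute $\eb$, then $d\ge8\eb^{-2}$, and then take $n$ large. By \eqref{6.k}, the map is a contraction of the ball.
\par
Since $l^2/q\le4d$, the function $V=l^2v/q$ is bounded in $\mathfrak A$ independently of $n$ and $T$. This gives the constants $M_j$, and the weight $\varpi$ gives \eqref{6.dec}. For $t\in[1,T-1]$ we have
$$
\Ree\langle W^2+i\kappa v_{yy}\rangle\ge\frac{\eb^2}2-C\eb^{5/2}-Cl^2q^{-2}\ge\frac{\eb^2}4.
$$
By \eqref{6.k} and \eqref{6.xi}, it follows that $\Dt\Ree\xi_0\ge-(n^2+3n)+4n$ on this interval. At all other times $|\Dt\xi_0|\le C_n$. This proves \eqref{6.gain}.
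\end{proof}

\subsection{Transfer to higher modes}
Fix a non-zero function $0\le\chi\in C_0^\infty(0,1)$. We enlarge the constants $M_j$ so that two conditions hold. First, they still bound the functions $V$ of Lemma \ref{Lem6.slow} after multiplication by any shift of a fixed smooth cut-off in time. Second, for every $m\in\mathbb Z^2\setminus\{0\}$ and all sufficiently small $\alpha>0$, they bound the field
\begin{equation}\label{6.kick}
U=\alpha\chi(t)\nabla^\perp\cos(m_1x+m_2y).
\end{equation}
This is possible since $|m|^j\le j!\,e^{|m|}$.
\par
We call a control {\it admissible} if it is supported in a finite time interval $[0,t_1]$ and $\|U\|_{C^j}\le M_j$ for all $j$. We write $\zeta_0\rightsquigarrow\zeta_1$ if for every $\delta>0$ there are such a control and $c\in\mathbb C$ for which the solution of \eqref{6.lin} with $\zeta(0)=\zeta_0$ satisfies $\|c\zeta(t_1)-\zeta_1\|<\delta$. Admissible controls can be concatenated, and the solution operators are linear and bounded. Hence this relation is transitive.

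\begin{proposition}\label{Prop6.step}
There is $n_0$ such that $e_{(0,n)}\rightsquigarrow e_{(0,n+1)}$ for all $n\ge n_0$.
\end{proposition}
\begin{proof}
Let $(k',k'')$ be either $((0,n),k)$ or $(k,(0,n+1))$, and let $m:=k''-k'$. Apply the control \eqref{6.kick} on $[0,1]$ to $\zeta(0)=e_{k'}$. By \eqref{6.eig},
$$
\zeta(1)=\sum_{r\in\mathbb Z}c_re_{k'+rm},\qquad c_1=\alpha c\,(m^\perp\cdot k')\Big(1-\frac{|m|^2}{|k'|^2}\Big)+O(\alpha^2),
$$
with $c\ne0$. The vectors $m$ and $k'$ are not parallel, and $|m|^2/|k'|^2\to2$ as $n\to\infty$. So we can fix an admissible $\alpha$ with $c_1\ne0$.
\par
For $r=-1$ and $r=2$ we have $|k'+rm|^2=5n^2+o(n^2)$. By convexity in $r$,
\begin{equation}\label{6.rest}
|k'+rm|^2\ge4n^2,\qquad r\ne0,1.
\end{equation}
If $(k',k'')=(k,(0,n+1))$, then $e_{k''}$ is the most slowly decaying mode present, by \eqref{6.k} and \eqref{6.rest}. Waiting with $U=0$, we get $e_k\rightsquigarrow e_{(0,n+1)}$.
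\par
Now let $(k',k'')=((0,n),k)$. We first wait with $U=0$ for a time $\tau$. Then we apply the shear flow of Lemma \ref{Lem6.slow}, with $T=4\tau$, for the time $T+\tau'$. The three parts of the solution with $r=1$, $r=0$ and $r\ne0,1$ have different wave numbers in $x$, so they evolve independently. We estimate their final norms, with constants depending on $n$ and $\tau'$ but not on $\tau$.
\par
By \eqref{6.k}, \eqref{6.dec} and \eqref{6.gain}, the part with $r=1$ has norm at least
$$
c\,e^{-(n^2+3n)\tau-4(n^2-n)\tau}=c\,e^{-5n^2\tau+n\tau}.
$$
The part with $r=0$ is not affected by the shear, so its norm is at most $Ce^{-5n^2\tau}$. The remaining part has wave numbers in $x$ of modulus at least $q$. The $L^2$-estimate for \eqref{6.shear} shows that, under the shear, it decays at a rate of at least $q^2-\|V_{yy}\|_{L^\infty}/q\ge q^2-1$. By \eqref{6.rest}, its final norm is at most
$$
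Ce^{-4n^2\tau-4(q^2-1)\tau}\le Ce^{-5n^2\tau}.
$$
Thus the part with $r=1$ dominates as $\tau\to\infty$. By \eqref{6.dec}, a multiple of the final state then lies within $C_ne^{-\tau'}+o(1)$ of $e_k$.
\par
It remains to switch the shear off smoothly during one more unit of time. By \eqref{6.dec}, the solution operator on this interval tends to $e^{-A}$ as $\tau'\to\infty$, uniformly in $\tau$. Choosing first $\tau'$ and then $\tau$ large, we get $e_{(0,n)}\rightsquigarrow e_k$.
\end{proof}

\subsection{Construction of the force}
To obtain solutions which are bounded backward in time, we use the instability of the Kolmogorov flow, see \cite{MeSi,Yu}. Namely, let $0<n_0<n_1$ be integers and let $\beta$ be large enough. Then equation \eqref{6.lin} with $U=U_*:=(0,\beta\sin n_1x)$ has a non-zero smooth solution
$$
e^{\lambda_*t}\sum_{r\in\mathbb Z}c_re_{(rn_1,n_0)},\qquad \Ree\lambda_*>0.
$$

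\begin{proof}[Proof of Theorem \ref{Th6.main}]
Take $n_0$ from Proposition \ref{Prop6.step} and $n_1=2n_0$. Multiplying \eqref{6.eig} by the complex conjugate of $(1-n_1^2A^{-1})\zeta$, we get
$$
\sum_r\big(\Ree\lambda_*+r^2n_1^2+n_0^2\big)\Big(1-\frac{n_1^2}{r^2n_1^2+n_0^2}\Big)|c_r|^2=0.
$$
All weights with $r\ne0$ are positive, so $c_0\ne0$. We switch $U_*$ off smoothly, during a fixed time interval which is so short that the coefficient of $e_{(0,n_0)}$ remains non-zero. After that, this mode decays more slowly than all other modes present.
\par
Let $n\ge n_0$ and $j\in\mathbb N$. We wait long enough, apply Proposition \ref{Prop6.step} repeatedly, and shift time. This gives a control $U=\U\Omega$ on the whole line, which equals $U_*$ near $-\infty$ and vanishes for $t\ge0$, and a solution $\zeta$ of \eqref{6.lin} with
$$
\|\zeta(0)-e^{iny}\|\le1/j.
$$
Each derivative of $U$ is bounded uniformly in $n$ and $j$. The solution $\zeta$ is smooth and decays exponentially, with all derivatives, as $t\to\pm\infty$.
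\par
Let $w$ be a positive multiple of $\Ree\zeta$ with $\|w\|_{C^{n+j}(\R\times\T^2)}\le1$. Then $\omega_\pm:=\Omega\pm w$ are complete bounded solutions of \eqref{2.ns} with the force
$$
h_{n,j}:=\U\big(\Dt\Omega+A\Omega+B(\Omega)+B(w)\big).
$$
They satisfy \eqref{6.main} with $\delta=1/j$, since $w$ solves the heat equation for $t\ge0$. For each $r$, all but finitely many pairs $(n,j)$ have $n+j>r+2$. Hence the family $h_{n,j}$ is bounded in every $C^r(\R\times\T^2)$.
\par
Arrange these forces in a sequence $h_i$ in which each of them occurs infinitely often. Choose times $t_i$ such that the intervals $[t_i-i-1,t_i+i+1]$ are disjoint. Using smooth cut-offs, we obtain a force $g$, bounded with all derivatives, such that $g(t)=h_i(t-t_i)$ for $|t-t_i|\le i$. Every $h_{n,j}$ then belongs to $\mathcal H(g)$. This proves the first claim.
\par
Suppose that the equation with the force $g$ has an IM over $P$ with Lipschitz constant $L$. Fix $n$ and $j$. For infinitely many $i$, the functions $\omega_\pm(t-t_i)$ solve this equation on $[t_i-i,t_i]$, with initial data in a fixed bounded set. By condition 3) of Definition \ref{Def2.IM}, the distances from $\omega_\pm(0)$ to $\mathcal M(t_i)$ tend to zero along this sequence. Condition 1) then gives
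$$
\|w(0)\|\le(1+L)\|Pw(0)\|.
$$
If $n$ is so large that $P\cos ny=0$ and $j$ is large enough, this contradicts \eqref{6.main}.
\end{proof}

\begin{remark}
The obstruction is not specific to graphs over spectral projectors. By \eqref{6.main}, the ratio
$$
\|\omega_+(1)-\omega_-(1)\|\,/\,\|\omega_+(0)-\omega_-(0)\|
$$
takes arbitrarily small values on the kernels $\mathcal K_h$. For solutions of an ODE with a Lipschitz right-hand side, this ratio is bounded below. So no bi-Lipschitz change of variables reduces the dynamics on these kernels to Lipschitz ODEs with constants uniform in $t$ and $h\in\mathcal H(g)$. On the sphere, Corollary \ref{Cor5.form} provides exactly such a reduction.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CV} V. Chepyzhov and M. Vishik, {\it Attractors for Equations of Mathematical Physics}, Amer. Math. Soc., Providence, RI, 2002.

\bibitem{EKZ} A. Eden, V. Kalantarov and S. Zelik, {\it Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors}, Russian Math. Surveys 68 (2013), 199--226.

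\bibitem{FST} C. Foias, G. Sell and R. Temam, {\it Inertial manifolds for nonlinear evolutionary equations}, J. Differential Equations 73 (1988), 309--353.

\bibitem{GG} C. Gal and Y. Guo, {\it Inertial manifolds for the hyperviscous Navier--Stokes equations}, J. Differential Equations 265 (2018), 4335--4374.

\bibitem{Il} A. Ilyin, {\it The Navier--Stokes and Euler equations on two-dimensional closed manifolds}, Math. USSR Sbornik 69 (1991), 559--579.

\bibitem{K18} A. Kostianko, {\it Inertial manifolds for the 3D modified-Leray-$\alpha$ model with periodic boundary conditions}, J. Dynam. Differential Equations 30 (2018), 1--24.

\bibitem{KZ17} A. Kostianko and S. Zelik, {\it Inertial manifolds for 1D reaction-diffusion-advection systems, Parts I and II}, Commun. Pure Appl. Anal. 16 (2017), 2357--2376, and 17 (2018), 285--317.

\bibitem{KZ22} A. Kostianko and S. Zelik, {\it Kwak transform and inertial manifolds revisited}, J. Dynam. Differential Equations 34 (2022), 2975--2995.

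\bibitem{Kw} M. Kwak, {\it Finite-dimensional inertial forms for the 2D Navier--Stokes equations}, Indiana Univ. Math. J. 41 (1992), 927--981.

\bibitem{LWZ} S. Lu, H. Wu and C. Zhong, {\it Attractors for nonautonomous 2D Navier--Stokes equations with normal external forces}, Discrete Contin. Dyn. Syst. 13 (2005), 701--719.

\bibitem{MS} J. Mallet-Paret and G. Sell, {\it Inertial manifolds for reaction diffusion equations in higher space dimensions}, J. Amer. Math. Soc. 1 (1988), 805--866.

\bibitem{MeSi} L. Meshalkin and Ya. Sinai, {\it Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid}, J. Appl. Math. Mech. 25 (1961), 1700--1705.

\bibitem{Me} V. Meshkov, {\it On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR Sbornik 72 (1992), 343--361.

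\bibitem{Ro} K. Rowan, {\it Superexponential dissipation enhancement on $\T^d$}, preprint, 2025.

\bibitem{Sj} J. Sj\"ostrand, {\it Asymptotic distribution of eigenfrequencies for damped wave equations}, Publ. Res. Inst. Math. Sci. 36 (2000), 573--611.

\bibitem{Tem} R. Temam, {\it Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, New York, 1997.

\bibitem{TW} R. Temam and S. Wang, {\it Inertial forms of Navier--Stokes equations on the sphere}, J. Funct. Anal. 117 (1993), 215--242.

\bibitem{V} J. Vukadinovic, {\it Inertial manifolds for a Smoluchowski equation on the unit sphere}, Comm. Math. Phys. 285 (2009), 975--990.

\bibitem{W} A. Weinstein, {\it Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. 44 (1977), 883--892.

\bibitem{XKSZ} Y. Xiong, A. Kostianko, C. Sun and S. Zelik, {\it Entropy estimates for uniform attractors of dissipative PDEs with non translation-compact external forces}, arXiv:2202.05590.

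\bibitem{Yu} V. Yudovich, {\it Example of the generation of a secondary stationary or periodic flow when there is loss of stability of the laminar flow of a viscous incompressible fluid}, J. Appl. Math. Mech. 29 (1965), 527--544.

\bibitem{Z14} S. Zelik, {\it Inertial manifolds and finite-dimensional reduction for dissipative PDEs}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014), 1245--1327.

\bibitem{Z15} S. Zelik, {\it Strong uniform attractors for non-autonomous dissipative PDEs with non translation-compact external forces}, Discrete Contin. Dyn. Syst. Ser. B 20 (2015), 781--810; arXiv:1404.5563.

\end{thebibliography}

\end{document}
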